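\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cRb}{\overline{\mathcal R}}

\title{On analytic approximation and separating functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Real analytic mappings, separating functions, fine approximation}

\begin{document}

\begin{abstract}
Kurzweil (1954) proved that continuous mappings on a separable Banach space with a separating polynomial are uniform limits of real analytic mappings. On $c_0$ this was known only for uniformly continuous mappings. We prove it for all continuous mappings, and we show that a separable space admits analytic approximation if and only if it has an analytic separating function. The proof controls the radius of convergence by a variable scalar factor, a device resembling one in the work of Lassalle and Turco on $p$-compact holomorphic mappings. We also obtain versions of the theorems of Whitney and Carleman on $c_0$ and $\ell_2$. Finally, we remove separability from Kurzweil's theorem, so that it holds on every Hilbert space.
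\end{abstract}
\maketitle

\section*{Introduction}

By a theorem of Whitney \cite{Wh}, a $C^k$ function on an open subset of $\R^n$ can be approximated, together with its derivatives, by real analytic functions, and the error may be any positive continuous function. Carleman \cite{Ca} had shown that entire functions suffice to approximate continuous functions on the line. In infinite dimensions the answer depends on the geometry of the space. Kurzweil \cite{Ku1} proved that every continuous mapping on an open subset of a separable Banach space $E$ is a uniform limit of analytic mappings, provided that $E$ has a separating polynomial. He showed that such a polynomial is necessary when $E$ is uniformly convex \cite{Ku2}. By the work of Deville \cite{De1,De2}, it is necessary whenever $E$ does not contain $c_0$.

The space $c_0$ has no separating polynomial, but it has the analytic separating function $\sum_n x_n^{2n}$. Fry \cite{Fr1} and Cepedello Boiso and H\'ajek \cite{CH} proved that \emph{uniformly} continuous functions on $c_0$ are uniform limits of analytic functions. The result of \cite{CH} covers the separable spaces with a separating function whose radius of analyticity is bounded below. For separable spaces with a separating polynomial, Azagra, Fry and Keener obtained analytic approximations with control of the Lipschitz constant \cite{AFK2}. They also approximated the first derivative of bounded Lipschitz functions, when this derivative is uniformly continuous \cite{AFK1}. An account of the subject is given in \cite[Chapter 7]{HJ}. These results leave open whether every continuous function on $c_0$ is a uniform limit of analytic functions. They also leave open the same question for nonseparable Hilbert spaces, where $C^\infty$ approximation is due to Toru\'nczyk \cite{To}. As far as we know, both questions have remained unanswered.

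In this article we answer both in the affirmative, and we determine all the separable spaces on which Kurzweil's conclusion holds. The obstacle on $c_0$ is the following. A continuous function requires copies of the separating function at arbitrarily small scales. Their radii of convergence tend to zero, whereas to prove that a series is analytic one needs to estimate all its terms on one complex ball.

To get around this we use a scalar factor resembling one in the work of Lassalle and Turco \cite[Section 3]{LT}. They decide whether a holomorphic mapping is $p$-compact at a point by summing the sizes of its Taylor components on one ball. In \cite[Example 3.8]{LT}, which adapts a construction of Dineen \cite{Di}, the $m$-th component carries the scalar factor $e_1'(x)^{m-2}$. This factor makes the sizes summable near the origin and leaves them unchanged at $e_1$. We insert such a factor in an arbitrary analytic mapping $h=\sum_mP_mh(0)$, that is, we pass to
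\begin{equation}\label{factor}
h(\lambda(x)x)=\sum_{m=0}^\infty\lambda(x)^mP_mh(0)(x).
\end{equation}
If $\lambda$ is real valued, the left-hand side is analytic wherever $\lambda$ is. It reproduces $h$ where $\lambda$ is close to $1$. On a bounded complex ball where $\lambda$ is small enough, it is holomorphic and bounded, however small the radius of convergence of $h$ may be.

Section~1 contains the notation and some elementary facts. In Section~2 we apply \eqref{factor} twice, first to construct analytic exhaustion functions and then to patch approximations along their level sets. In Section~3 we prove that a separable space admits analytic approximation exactly when it has an analytic separating function (Theorem~\ref{main}). This applies to $c_0$, to $C(K)$ for every countable compact space $K$, and to every separable space with an analytic norm.

Section~4 deals with derivatives. On separable spaces with an analytic norm, among them $c_0$ and $\ell_2$, we prove Whitney's theorem for all $C^1$ functions (Theorem~\ref{C1}). On $\ell_2$ we approximate $C^\infty$ mappings with any finite number of derivatives (Theorem~\ref{Ck}). In Section~5 we show that continuous mappings on $c_0$ and $\ell_2$ can even be approximated by entire mappings (Theorem~\ref{carleman}).

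The last section extends Kurzweil's theorem to spaces of arbitrary density (Theorem~\ref{nonsep}). Two cases are not treated here: nonseparable spaces containing $c_0$, and the approximation of $k\ge2$ derivatives of a mapping which is only of class $C^k$.

Our general references are \cite{DGZ,HJ} for smoothness in Banach spaces and \cite{BS,Mu} for analytic mappings.

\section{Preliminaries}

The letters $E$ and $F$ stand for real Banach spaces, and $U$ for a nonempty open subset of $E$. We write $\tilde E$ for the complexification of $E$, with a norm extending that of $E$. The open balls of $E$ and $\tilde E$ are $B(x,r)$ and $\tilde B(x,r)$. A mapping $f\colon U\to F$ is \emph{analytic} if, near each point, it extends to a bounded holomorphic mapping from a ball of $\tilde E$ into $\tilde F$. We denote the extension by the same letter. A mapping $f\colon E\to F$ is \emph{entire} if it extends holomorphically to all of $\tilde E$. In the notation for spaces of mappings, $F$ is omitted when $F=\R$.

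Let $k\ge0$ be an integer. For $f\in C^k(U;F)$ and $S\subset U$ put
$$
|f|_k(x)=\sum_{j=0}^k\frac{\|D^jf(x)\|}{j!},\qquad \|f\|_{k,S}=\sup_{x\in S}|f|_k(x).
$$
Leibniz's rule gives $|uf|_k\le|u|_k|f|_k$ for scalar $u$. We say that $f$ is \emph{$C^k$-finely approximable} by a class of mappings if, for every continuous $\ep\colon U\to(0,\infty)$, there is $g$ in the class with $|f-g|_k\le\ep$ on $U$.

We denote by $\cA_k(E;F)$ the space of analytic mappings $f\colon E\to F$ such that $\|f\|_{k,S}<\infty$ for every bounded set $S$. These classes contain the continuous polynomials and are stable under products and composition.

\begin{definition}
A \emph{separating function} on $E$ is an analytic function $q\colon E\to\R$ such that $q(0)=0$ and $q(x)\ge1$ whenever $\|x\|\ge1$.
\end{definition}

As usual, a \emph{separating polynomial} is a continuous polynomial which vanishes at $0$ and is bounded away from zero on the unit sphere. By adding suitable even powers of its homogeneous components and multiplying by a constant, we obtain a homogeneous polynomial $P$ of even degree $d$ with $P(x)\ge\|x\|^d$. This $P$ is a separating function.

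Throughout, $\beta\colon\R\to[0,1]$ is a fixed $C^\infty$ function equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$.

Suppose that $k$ and a separating function $q\in\cA_k(E)$ have been chosen. We fix $0<\varrho<1$ such that $q$ is holomorphic, with $|q|\le\frac12$, on $\tilde B(0,\varrho)$. We also introduce three classes, which depend on $q$.
\begin{itemize}
\item $\cR(E;F)$ consists of the finite sums of products $q_1\cdots q_mQ$, $m\ge0$, where $Q\colon E\to F$ is a continuous polynomial and $q_i(x)=q(t_ix+x_i)$ with $t_i\in\R$, $x_i\in E$. It is contained in $\cA_k(E;F)$.
\item For a bounded open set $O$, $\cRb_k(O;F)$ consists of the $C^k$ mappings on $O$ which are $\|\cdot\|_{k,O}$-limits of members of $\cR(E;F)$.
\item $\cS_k(U;F)$ consists of the $C^\infty$ mappings on $U$ which belong to $\cRb_k$ on some ball around each point.
\end{itemize}

\begin{lemma}\label{algebra}
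The classes $\cRb_k(O;\cdot)$ are stable under sums and continuous multilinear operations. If $u\in\cRb_k(O;\R^N)$ and $G\in C^\infty(\R^N;F)$, then $G\circ u\in\cRb_k(O;F)$. The same holds for $\cS_k(U;\cdot)$, where the sums may be locally finite and $G$ need only be defined on an open set containing $u(U)$.
\end{lemma}

\begin{proof}
The first assertion holds for $\cR$ and passes to the limit by Leibniz's rule. For the second, approximate $G$ in the $C^k$ norm by polynomials $G_i$ on a cube containing the bounded set $u(O)$. Then $G_i\circ u\in\cRb_k(O;F)$, and $G_i\circ u\to G\circ u$ by the chain rule. The assertions on $\cS_k$ are local and follow from these.
\end{proof}

The function $b=\beta\circ q$ equals $1$ on $B(0,\varrho)$ and vanishes off $B(0,1)$. To a finite or infinite sequence of balls $B(x_n,r_n)$ we associate the functions
\begin{equation}\label{partition}
\phi_n(x)=b\Big(\frac{x-x_n}{r_n}\Big)\prod_{i<n}\Big(1-b\Big(\frac{x-x_i}{r_i}\Big)\Big).
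\end{equation}
Each $\phi_n$ is $C^\infty$, vanishes off $B(x_n,r_n)$, satisfies $\|\phi_n\|_{k,E}<\infty$ and belongs to $\cRb_k(O)$ for every bounded open $O$. On $\bigcup_nB(x_n,\varrho r_n)$ these functions form a locally finite partition of unity.

Suppose that $E$ is separable and that a ball $B(x,r(x))\subset U$ is given for each $x\in U$. By Lindel\"of's theorem there are points $x_n$ such that, with $r_n=r(x_n)$, the balls $B(x_n,\varrho r_n/2)$ cover $U$. We then say that the balls $B(x_n,r_n)$ are \emph{selected from} $r$.

\section{The analytic exhaustion functions}

The spaces in this section need not be separable. In the first lemma, the model for $\Phi_n(\lambda,x)$ is $q(\lambda(x-x_n)/r_n)$. The value of each $\Phi_n$ determines the scalar factor in the next one. Once a factor is small, all the later terms are holomorphic on one fixed set.

\begin{lemma}\label{exhaustion}
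Let $C_n\subset D_n$, $n\ge1$, be bounded subsets of $U$ with $\bigcup_nC_n=U$. Suppose that the functions $\Phi_n\in\cA_k(\R\times E)$ have the following properties.
\begin{enumerate}
\item[(a)] For every $R>0$ there is $\eta>0$ such that $\Phi_n$ has a holomorphic extension, of modulus at most $\frac12$, to $\{(\lambda,z)\in\C\times\tilde E\colon|\lambda|<\eta,\ \|z\|<R\}$.
\item[(b)] $|\Phi_n|\le\frac12$ on $[0,2]\times C_n$.
\item[(c)] $|\Phi_n|\ge1$ on $[1,2]\times(E\setminus D_n)$.
\end{enumerate}
Then there is an analytic function $s\colon U\to[1,\infty)$ such that the sets $U_n=\{x\in U\colon s(x)\le n\}$ satisfy
$$
U_n\subset D_1\cup\dots\cup D_n\qquad\text{and}\qquad\|s\|_{k,U_n}<\infty .
$$
\end{lemma}

\begin{proof}
Take an increasing sequence $(R_n)_n$ with $D_n\subset B(0,R_n)$. By (a) there is $0<\eta_n\le1$ such that $\Phi_n$ is holomorphic, with $|\Phi_n|\le\frac12$, on
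$$
\Omega_n=\{(\lambda,z)\colon|\lambda|<2\eta_n,\ \|z\|<2R_n\}.
$$
Let $\theta_n(\zeta)=2(1-\exp(-\zeta^{2m_n}))$, where the integer $m_n$ is so large that
\begin{equation}\label{theta}
|\theta_n(\zeta)|\le2^{-n}\eta_{n+1}\qquad\text{for }\zeta\in\C,\ |\zeta|\le\tfrac12 .
\end{equation}
For real $t$ we have $0\le\theta_n(t)<2$, and $\theta_n(t)>1$ if $|t|\ge1$. Define
$$
\lambda_1=1,\qquad\lambda_{n+1}(x)=\theta_n\big(\Phi_n(\lambda_n(x),x)\big),\qquad s=\sum_{n=1}^\infty\frac{\lambda_n}{\eta_n}.
$$
Each $\lambda_n$ belongs to $\cA_k(E)$ and takes values in $[0,2)$. Clearly $s\ge1$.

By \eqref{theta}, the holomorphic mapping $T_n(\lambda,z)=(\theta_n(\Phi_n(\lambda,z)),z)$ sends $\Omega_n$ into $\Omega_{n+1}$. For $m>n$, let $\Lambda_{n,m}$ be the first coordinate of $T_{m-1}\circ\dots\circ T_n$. It is holomorphic on $\Omega_n$, with $|\Lambda_{n,m}|\le2^{-m+1}\eta_m$. Hence $S_n=\sum_{m>n}\Lambda_{n,m}/\eta_m$ is holomorphic and bounded by $1$ on $\Omega_n$. On the open set
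$$
V_n=\{x\in E\colon\lambda_n(x)<\eta_n,\ \|x\|<R_n\}
$$
we have
$$
s(x)=\sum_{m\le n}\frac{\lambda_m(x)}{\eta_m}+S_n(\lambda_n(x),x).
$$
So $s$ is finite and analytic on $V_n$. The points $(\lambda_n(x),x)$, $x\in V_n$, keep a fixed positive distance from the complement of $\Omega_n$. Thus the Cauchy inequalities give $\|s\|_{k,V_n}<\infty$. By (b) and \eqref{theta}, $C_n\subset V_{n+1}$, and therefore $s$ is analytic on $U$.

If $x\notin D_1\cup\dots\cup D_n$, then (c) gives $\lambda_i(x)\ge1$ successively for $i=1,\dots,n+1$, so that $s(x)\ge n+1$. This proves the inclusion. Finally, let $x\in U_n$. Then $\|x\|<R_n$, and one of the $n+1$ numbers $\lambda_m(x)/\eta_m$, $n\le m\le2n$, is less than $1$. Hence $U_n\subset V_n\cup\dots\cup V_{2n}$, and $\|s\|_{k,U_n}<\infty$.
\end{proof}

To patch approximations along the level sets of $s$ we need entire functions of one variable. The next lemma belongs to the classical theory of \cite{Ca,Wh}. We prove it in the form that we use.

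\begin{lemma}\label{onevar}
Let $r>0$, let $\varphi\in C^\infty(\R)$ have compact support in $[2r,\infty)$, and let $\delta\colon[0,\infty)\to(0,\infty)$ be nonincreasing. There is an entire function $\mu$, real on $\R$, such that $|\mu(\zeta)|\le\delta(0)$ for $|\zeta|\le r$ and
$$
|(\mu-\varphi)^{(j)}(t)|\le\delta(t)\qquad\text{for }t\ge0,\ 0\le j\le k.
$$
\end{lemma}

\begin{proof}
If $c$ is large and the integers $m_n$ increase fast enough, the entire function $\omega(\zeta)=c+\sum_{n\ge1}(\zeta/n)^{m_n}$ satisfies $\omega(t)\ge2t-\log\delta(t)$ for $t\ge0$. Put
$$
w(t)=\int_t^\infty\frac{(u-t)^k}{k!}e^{-\omega(u)}\,du>0 .
$$
Since $w^{(k+1)}=\pm e^{-\omega}$, the function $w$ is entire. For $t\ge0$ and $j\le k$,
$$
|w^{(j)}(t)|\le\int_t^\infty e^ue^{-2u}\delta(u)\,du\le\delta(t).
$$
Let $\psi=\varphi/w$ and $\psi_K(\zeta)=\sqrt{K/\pi}\int\psi(t)e^{-K(\zeta-t)^2}dt$. As $K\to\infty$, we have $\psi_K^{(j)}\to\psi^{(j)}$ uniformly on $\R$ for each $j$. Also, $\psi_K\to0$ uniformly on $|\zeta|\le r$, because there $\operatorname{Re}(\zeta-t)^2\ge t^2/2-r^2\ge r^2$ for $t\ge2r$. As $w\psi_K-\varphi=w(\psi_K-\psi)$, the function $\mu=w\psi_K$ works for large $K$.
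\end{proof}

\begin{proposition}\label{patching}
Let $q\in\cA_k(E)$ be a separating function, let $f\in C^k(U;F)$ and let $\ep\colon U\to(0,\infty)$. Let $s\colon U\to[1,\infty)$ be analytic, and put $U_n=\{s\le n\}$. Assume that for each $n$:
\begin{enumerate}
\item[(a)] $\|s\|_{k,U_n}<\infty$ and $\inf_{U_n}\ep>0$;
\item[(b)] there are $\eta>0$ and a bounded open set $O_n$ such that $U_n+B(0,\eta)\subset O_n\subset U$ and $f\in\cRb_k(O_n;F)$;
\item[(c)] for $j\le k$, $D^jf(y)-D^jf(x)\to0$ as $\|y-x\|\to0$, uniformly for $x\in U_n$.
\end{enumerate}
Then there is an analytic mapping $g\colon U\to F$ with $|f-g|_k\le\ep$. If $U=E$ and both $q$ and $s$ are entire, then $g$ can be taken entire.
\end{proposition}

\begin{proof}
For $n\ge0$ let $\varphi_n(t)=\beta(2^{-n-1}t)-\beta(2^{-n}t)$. This function is supported in $I_n=[2^{n-1},2^{n+1}]$, and $\sum_n\varphi_n=1$ on $[1,\infty)$. Put $K_n=s^{-1}(I_n)$. We construct the $n$-th term of $g$ in two steps, omitting it if $K_n$ is empty.

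\emph{The inner factor.} Write $O=O_{2^{n+1}}$. By (a), there is $\ep_n>0$ such that $\ep_n|\varphi_n\circ s|_k\le2^{-n-2}\ep$ on $K_n$. By the chain rule, there is a constant $c_k$, depending only on $k$, such that
$$
\|u\circ J\|_{k,K_n}\le c_k\|u\|_{k,O}
$$
whenever $u$ and $J$ are $C^k$ mappings with $J(K_n)\subset O$ and $\|J-\mathrm{id}\|_{k,K_n}\le1$. Use (b) to choose $h_n\in\cR(E;F)$ with $c_k\|h_n-f\|_{k,O}\le\ep_n/2$. There are $\varrho_n,M_n>0$ such that $h_n$ is holomorphic and bounded by $M_n$ on $\tilde B(0,\varrho_n)$.

Apply Lemma~\ref{onevar}, with $r=2^{n-3}$ and a constant $\delta$, to a function equal to $1$ near $I_n$. Call the result $\nu_n$, and put
$$
J_n(x)=\nu_n(s(x))\,x,\qquad G_n=h_n\circ J_n .
$$
Since $K_n$ is bounded, (a) gives $\|J_n-\mathrm{id}\|_{k,K_n}\to0$ as $\delta\to0$. By (b), (c) and the chain rule, $J_n(K_n)\subset O$ for small $\delta$, and $\|f\circ J_n-f\|_{k,K_n}\to0$. Now $G_n-f=(h_n-f)\circ J_n+(f\circ J_n-f)$ near $K_n$. So we may fix $\delta$ so that
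\begin{equation}\label{inner}
\|G_n-f\|_{k,K_n}\le\ep_n,\qquad|\nu_n(\zeta)|<\frac{\varrho_n}{n+1}\quad\text{for }|\zeta|\le2^{n-3}.
\end{equation}

\emph{The outer factor.} The mapping $G_n$ is analytic on $U$. Since $h_n\in\cA_k(E;F)$, we have $\|G_n\|_{k,U_m}<\infty$ for every $m$. Hence there are constants $c_{n,m}$ such that, for every $\psi\in C^\infty(\R)$ and $x\in U_m$,
$$
|(\psi\circ s)G_n|_k(x)\le c_{n,m}\max_{j\le k}|\psi^{(j)}(s(x))|.
$$
Take a positive nonincreasing function $\delta$ with $\delta(0)\le2^{-n}/M_n$ and with $c_{n,m}\delta(t)\le2^{-n-2}\inf_{U_m}\ep$ for $m-1<t\le m$. Lemma~\ref{onevar}, applied to $\varphi_n$, gives an entire function $\mu_n$ such that
\begin{equation}\label{outer}
\big|((\mu_n-\varphi_n)\circ s)\,G_n\big|_k\le2^{-n-2}\ep\ \text{ on }U,\qquad|\mu_n(\zeta)|\le\frac{2^{-n}}{M_n}\ \text{ for }|\zeta|\le2^{n-3}.
\end{equation}

\emph{The sum.} Define
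$$
g(x)=\sum_n\mu_n(s(x))\,h_n\big(\nu_n(s(x))\,x\big).
$$
Let $x_0\in U$, and let $V$ be a complex ball around $x_0$ on which $s$ is holomorphic and bounded. For all large $n$ we have $|s(z)|\le2^{n-3}$ and $\|z\|\le n+1$ on $V$. By \eqref{inner} and \eqref{outer}, the $n$-th term is then holomorphic on $V$ and bounded there by $2^{-n}$. The finitely many other terms are analytic on $U$. Thus $g$ is analytic, and the series can be differentiated term by term. If $q$ and $s$ are entire, every term is entire and the same argument applies at each $x_0\in\tilde E$. Finally,
$$
g-f=\sum_n((\mu_n-\varphi_n)\circ s)\,G_n+\sum_n(\varphi_n\circ s)(G_n-f),
$$
and so $|g-f|_k\le2\sum_{n\ge0}2^{-n-2}\ep=\ep$.
\end{proof}

\section{The approximation theorem for separable spaces}

On a separable space, the results of Section~2 reduce analytic approximation to a local question.

\begin{proposition}\label{local-global}
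Let $E$ be separable and let $q\in\cA_k(E)$ be a separating function. Then every $f\in\cS_k(U;F)$ is $C^k$-finely approximable by analytic mappings.
\end{proposition}

\begin{proof}
Let $\ep\colon U\to(0,\infty)$ be continuous. For $x\in U$, choose $r(x)>0$ so that the ball $B_x=B(x,3r(x)/\varrho)$ lies in $U$ and
$$
f\in\cRb_k(B_x;F),\qquad\|f\|_{k+1,B_x}<\infty,\qquad\inf_{B_x}\ep>0 .
$$
Select balls $D_n=B(x_n,r_n)$ from $r$, and put
$$
C_n=B(x_n,\varrho r_n/2),\qquad\Phi_n(\lambda,x)=q\Big(\lambda\,\frac{x-x_n}{r_n}\Big).
$$
Condition (a) of Lemma~\ref{exhaustion} holds with $\eta=\varrho r_n/(R+\|x_n\|)$. The argument of $q$ has norm less than $\varrho$ on $[0,2]\times C_n$, and at least $1$ on $[1,2]\times(E\setminus D_n)$. This gives (b) and (c). Let $s$ be the function provided by the lemma.

We verify the hypotheses of Proposition~\ref{patching}. Conditions (a) and (c) follow from $\|s\|_{k,U_n}<\infty$, the inclusion $U_n\subset D_1\cup\dots\cup D_n$ and the choice of $r$. For (b), take $O_n=\bigcup_{i\le n}B(x_i,2r_i)$ and $\eta=\min_{i\le n}r_i$. Let $\phi_1,\dots,\phi_n$ be associated by \eqref{partition} to the balls $B(x_i,2r_i/\varrho)$. Their sum is $1$ on $O_n$. For every $h\in\cR(E;F)$ we have $\phi_ih\in\cRb_k(O_n;F)$ and
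$$
\|\phi_if-\phi_ih\|_{k,O_n}\le\|\phi_i\|_{k,E}\,\|f-h\|_{k,B_{x_i}} .
$$
The right-hand side can be made arbitrarily small. Hence $f=\sum_{i\le n}\phi_if$ belongs to $\cRb_k(O_n;F)$, and Proposition~\ref{patching} applies.
\end{proof}

\begin{theorem}\label{main}
For a separable Banach space $E$, the three conditions below are equivalent.
\begin{enumerate}
\item[(i)] $E$ has a separating function.
\item[(ii)] For every open set $U\subset E$ and every Banach space $F$, each continuous mapping $f\colon U\to F$ is $C^0$-finely approximable by analytic mappings.
\item[(iii)] The norm of $E$ is a uniform limit of analytic functions on $E$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (i). If $q$ is a separating function, so is $2(1-e^{-q^2})$. We may therefore suppose that $q$ is bounded, so that $q\in\cA_0(E)$. Given $f$ and a continuous $\ep>0$, choose $r(x)$ such that $B(x,r(x))\subset U$ and $\|f(y)-f(x)\|\le\ep(y)/2$ for $y$ in this ball. Select balls from $r$ and form the functions \eqref{partition}. Then $f_0=\sum_n\phi_nf(x_n)$ belongs to $\cS_0(U;F)$, and $\|f-f_0\|\le\ep/2$ on $U$. Proposition~\ref{local-global}, applied to $f_0$, gives (ii).

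Clearly (ii) implies (iii). If $g$ is analytic and $|g(x)-\|x\||\le1$ on $E$, then $g(3x)-g(0)$ is a separating function. So (iii) implies (i).
\end{proof}

\begin{example}\label{examples}
The following spaces have a separating function in $\cA_1(E)$, and hence satisfy Theorem~\ref{main}: $c_0$, $C(K)$ for $K$ compact and countable, and every separable space with an equivalent norm that is analytic off the origin.
\end{example}

\begin{proof}
The spaces $c_0$ and $C(K)$, $K$ countable, are separable and isomorphically polyhedral. By a theorem of Deville, Fonf and H\'ajek \cite{DFH}, every such space has an equivalent norm that is analytic off the origin. Given a norm $N$ of this kind, write $E=H\oplus\R e$ with $H$ a closed hyperplane, and put $u(h+te)=N(h+e)+t^2$. Then $u\in\cA_1(E)$ and $u(x)\to\infty$ as $\|x\|\to\infty$. For large $R$, the function $u(Rx)-u(0)$ is separating.
\end{proof}

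\section{The approximation of derivatives}

In view of Proposition~\ref{local-global}, it is enough to approximate by members of $\cS_k$. We show that known methods of $C^\infty$ approximation can be carried out inside this class. The next lemma uses the sup-partitions of unity of Fry \cite{Fr2}; see also \cite{HJ0}. The passage from Lipschitz to $C^1$ approximation, and the mapping $T$ in Theorem~\ref{Ck}, go back to Moulis \cite{Mo}.

\begin{lemma}\label{lipschitz}
Let $E$ be separable and let $q\in\cA_1(E)$ be a separating function. There is a constant $L$ such that, for every bounded Lipschitz function $f\colon E\to\R$ and every $\delta>0$, some $g\in\cS_1(E)$ satisfies $|f-g|\le\delta$ and $\|Dg\|\le L\operatorname{Lip}(f)$.
\end{lemma}

\begin{proof}
Take an even convex $C^\infty$ function $M$ which vanishes exactly on $[-\frac12,\frac12]$ and has $M(1)=1$. On finitely supported sequences consider the norm
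$$
N(t)=\inf\Big\{\nu>0\colon\sum_iM(t_i/\nu)\le1\Big\}.
$$
We have $\|t\|_\infty\le N(t)\le2\|t\|_\infty$. By the implicit function theorem, $N$ is $C^\infty$ on each $\R^m\setminus\{0\}$. So $\Psi=1-\beta\circ N$ is $C^\infty$ on each $\R^m$ and Lipschitz for $\|\cdot\|_\infty$. It equals $0$ if $\|t\|_\infty\le\frac14$, and $1$ if $\|t\|_\infty\ge1$.

Let $(x_n)_n$ be dense in $E$, and put
$$
b_n=b(\cdot-x_n),\qquad\psi_n=\Psi(4b_n)\big(1-\Psi(b_1,\dots,b_{n-1})\big).
$$
The functions $\psi_n$ belong to $\cS_1(E)$, have a common Lipschitz constant and vanish off $B(x_n,1)$. Near each point some $b_i$ equals $1$, and there $\psi_n=0$ for all $n>i$. If $n$ is the first index with $b_n(x)\ge\frac14$, then $\psi_n(x)=1$.

For $S\subset E$, let $I=\{n\colon B(x_n,1)\cap S\ne\emptyset\}$ and $u_S=\Psi((\psi_n)_{n\in I})$. Then $u_S\in\cS_1(E)$ and $0\le u_S\le1$. This function equals $1$ on $S$, and $0$ at the points at distance at least $2$ from $S$. It is Lipschitz with a constant $L_0$ independent of $S$.

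After rescaling and adding a constant, we may assume that $f\ge0$, $\operatorname{Lip}(f)=1$ and $\delta=2$. Let $u_j=u_{\{f\ge2j\}}$ and $g=2\sum_{j\ge1}u_j$, which is a finite sum. Suppose that $2j-2\le f(x)\le2j$. Then $u_i(x)=1$ for $i<j$, and $u_i(x)=0$ for $i>j$. These are extreme values, so $Du_i(x)=0$ for $i\ne j$. Therefore $|f(x)-g(x)|\le2$ and $\|Dg(x)\|\le2L_0$.
\end{proof}

\begin{theorem}\label{C1}
Let $E$ be a separable space with a separating function in $\cA_1(E)$. Then every $f\in C^1(U)$ is $C^1$-finely approximable by analytic functions. This applies to the spaces of Example~\ref{examples} and to separable spaces with a separating polynomial.
\end{theorem}

\begin{proof}
Given a continuous $\ep>0$, choose $r(x)$ such that $B(x,2r(x))\subset U$ and, on this ball,
$$
\ep\ge\frac{\ep(x)}2,\qquad\|Df-Df(x)\|\le\frac{\ep(x)}{4(1+L)} .
$$
Select balls from $r$ and form the functions \eqref{partition}. Let $\ell_n=Df(x_n)\in E'$. The restriction of $f-\ell_n$ to $B(x_n,2r_n)$ extends to a bounded function $f_n$ on $E$ with $\operatorname{Lip}(f_n)\le\ep(x_n)/(4(1+L))$. Let $g_n$ be given by Lemma~\ref{lipschitz} for $f_n$, with an error $\delta_n$ such that $\delta_n\|\phi_n\|_{1,E}\le2^{-n-2}\ep(x_n)$.

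The function $g=\sum_n\phi_n(\ell_n+g_n)$ belongs to $\cS_1(U)$, and $g-f=\sum_n\phi_n(g_n-f_n)$. At a point $x$, only indices with $\ep(x_n)\le2\ep(x)$ contribute. Hence
$$
|g-f|_1(x)\le\sum_n|\phi_n|_1(x)\,\delta_n+\sum_n\phi_n(x)\frac{\ep(x_n)}4\le\ep(x).
$$
Since $\ep$ is arbitrary, Proposition~\ref{local-global} finishes the proof.
\end{proof}

\begin{theorem}\label{Ck}
Let $E=\ell_p$, with $p$ an even integer, and let $k\ge0$. Then every $f\in C^\infty(U;F)$ is $C^k$-finely approximable by analytic mappings.
\end{theorem}

\begin{proof}
Let $t_n(x)=\sum_{i\ge n}x_i^p$ and $q=t_1$. Define
$$
T(x)=\sum_n\beta(t_n(x))\,x_ne_n .
$$
Locally, $x-T(x)$ has only finitely many nonzero coordinates. So $T\in\cS_k(E;E)$ by Lemma~\ref{algebra}. The coordinates $x_n$ with $t_n(x)<1$ form a vector of norm less than $1$, and hence $\|T(x)\|\le1$.

The function $\beta_n=\beta\circ t_n$ is the composition of $b$ with a projection of norm one. Thus $\|D^j\beta_n\|\le c_j$, with $c_j$ independent of $n$, and $D^j\beta_n(x)=0$ if $t_n(x)\ge1$. For $j\ge1$, the $n$-th coordinate of $D^jT(x)(h^j)$ is
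$$
x_nD^j\beta_n(x)(h^j)+jh_nD^{j-1}\beta_n(x)(h^{j-1}).
$$
It follows that $\|D^jT(x)(h^j)\|\le c_j+jc_{j-1}$ for $\|h\|\le1$. Therefore the mappings $T_r(x)=rT(x/r)$ satisfy $\|D^jT_r\|=O(r^{1-j})$, uniformly on $E$, for each $j\ge0$.

Fix $x_0\in U$ and $0<r_0<1$ with $B(x_0,2r_0)\subset U$ and $\|f\|_{2k+1,B(x_0,2r_0)}<\infty$. For $0<r<r_0$ and $x\in B_0=B(x_0,r_0)$, put
$$
f_r(x)=\sum_{j=0}^k\frac1{j!}D^jf\big(x-T_r(x)\big)\big(T_r(x)^j\big).
$$
Since $\mathrm{id}-T_r$ locally takes values in a finite dimensional space, Lemma~\ref{algebra} gives $f_r\in\cS_k(B_0;F)$. By Taylor's formula,
$$
f(x)-f_r(x)=\int_0^1\frac{t^k}{k!}D^{k+1}f\big(x-tT_r(x)\big)\big(T_r(x)^{k+1}\big)\,dt .
$$
For $i\le k$, the $i$-th derivative of $x\mapsto D^{k+1}f(x-tT_r(x))$ is $O(r^{-i})$, uniformly in $x$ and $t$. By Leibniz's rule, $\|D^j(f-f_r)\|=O(r^{k+1-j})$ for $j\le k$. Thus $\|f-f_r\|_{k,B_0}\to0$ as $r\to0$.

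Now let $\ep>0$ be continuous. Select balls $B(y_n,r_n)$ such that, on $B_n=B(y_n,2r_n)\subset U$, the mapping $f$ is a $\|\cdot\|_{k,B_n}$-limit of members of $\cS_k(B_n;F)$ and $\inf_{B_n}\ep>0$. Form the functions \eqref{partition}, and choose $g_n\in\cS_k(B_n;F)$ with
$$
\|\phi_n\|_{k,E}\,\|f-g_n\|_{k,B_n}\le2^{-n}\inf_{B_n}\ep .
$$
Then $g=\sum_n\phi_ng_n$ belongs to $\cS_k(U;F)$ and $|f-g|_k\le\ep$. We conclude by Proposition~\ref{local-global}.
\end{proof}

\section{Entire mappings and Carleman approximation}

In this section $E$ is $c_0$, or $\ell_p$ with $p$ an even integer. We put $t_0=1$ and, for $n\ge1$,
$$
q_0(x)=\sum_ix_i^{2i},\quad t_n(x)=x_n^2\quad\text{on }c_0;\qquad
q_0(x)=\sum_ix_i^p,\quad t_n(x)=\sum_{i\ge n}x_i^p\quad\text{on }\ell_p.
$$
These functions are entire and nonnegative on $E$. The function $q_0$ is separating and has bounded sublevel sets.

To use the last assertion of Proposition~\ref{patching} we need an entire exhaustion function. The next result is related to the holomorphic domination of Lempert \cite{Le} and Patyi \cite{Pa}, where a function on a complex space is dominated by the norm of a vector valued holomorphic mapping. Here the majorant must be scalar and real on $E$.

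\begin{proposition}\label{domination}
For every locally bounded function $u\colon E\to[0,\infty)$ there is an entire function $s\colon E\to[1,\infty)$ with $s\ge u$.
\end{proposition}

\begin{proof}
For $x\in E$, let $n_0(x)$ be the integer part of $q_0(x)$. For $i\ge1$, let $n_i(x)$ be the largest $n\ge0$ with $t_n(x)>2^{-i}$. For a finite sequence $\sigma=(n_0,\dots,n_j)$ of nonnegative integers, put
$$
Q_\sigma=\{x\in E\colon n_i(x)\le n_i\text{ for }0\le i\le j\}.
$$
Every infinite sequence $(n_i)_i$ has an initial segment $\sigma$ such that $u$ is bounded on $Q_\sigma$. Otherwise there would be points $y_j\in Q_{(n_0,\dots,n_j)}$ with $u(y_j)>j$. They form a bounded set with uniformly small tails, hence a relatively compact set, and this contradicts the local boundedness of $u$.

Let $\Sigma$ be the set of those $\sigma$ such that $u$ is bounded on $Q_\sigma$, but not on $Q_{\sigma'}$ for any nonempty proper initial segment $\sigma'$. For $\sigma=(n_0,\dots,n_j)\in\Sigma$ define
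$$
h_\sigma=\big(2e^{q_0-n_0}\big)^{2^j}\prod_{i=1}^j\big(2^it_{n_i}\big)^{2^{j-i}} .
$$
This function is entire and nonnegative on $E$. For each $x\in E$, some initial segment $\sigma$ of $(n_i(x))_i$ belongs to $\Sigma$. For this $\sigma$ we have $x\in Q_\sigma$ and $h_\sigma(x)\ge2$.

We claim that each $z_0\in\tilde E$ has a neighborhood on which $|h_\sigma|\le\frac12$ for all but finitely many $\sigma\in\Sigma$. Choose $M\ge1$ and a neighborhood $V$ of $z_0$ on which $|q_0|\le M$ and $|t_n|\le M$ for all $n$. Since $\prod_{i\ge1}(2^iM)^{2^{-i}}=4M$, we have on $V$
\begin{equation}\label{monomial}
|h_\sigma|^{2^{-j}}\le8Me^M\,e^{-n_0}\prod_{i=1}^j\Big(\frac{|t_{n_i}|}M\Big)^{2^{-i}} .
\end{equation}
Let $c=(16Me^M)^{-1}$ and take $N_0$ with $e^{-N_0}\le c$. For $i\ge1$, take $N_i$ and a neighborhood $V_i$ of $z_0$ such that $|t_n|\le c^{2^i}$ on $V_i$ for all $n>N_i$. There is $J$ such that $u$ is bounded on $Q_{(N_0,\dots,N_J)}$.

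If $\sigma\in\Sigma$ satisfies $n_i\le N_i$ for all $i\le\min\{j,J\}$, then $j\le J$ by the definition of $\Sigma$. There are only finitely many such $\sigma$. For every other $\sigma$, one of the factors following $8Me^M$ in \eqref{monomial} is at most $c$ on $V\cap V_1\cap\dots\cap V_J$, and the rest are at most $1$. This proves the claim.

Enumerate $\Sigma$ as $(\sigma_l)_l$, and choose integers $m_l\ge l$ with $u\le2^{m_l}$ on $Q_{\sigma_l}$. By the claim, $s=1+\sum_lh_{\sigma_l}^{m_l}$ is entire, and $s\ge u$ on $E$.
\end{proof}

\begin{theorem}\label{carleman}
Let $E$ be $c_0$, or $\ell_p$ with $p$ an even integer. Then every continuous mapping $f\colon E\to F$ is $C^0$-finely approximable by entire mappings.
\end{theorem}

\begin{proof}
Take $k=0$ and the entire separating function $q=2(1-e^{-q_0^2})$, which is bounded on $E$. As in Theorem~\ref{main}, we may assume that $f\in\cS_0(E;F)$. Choose the balls $D_n$ as in the proof of Proposition~\ref{local-global}. The function $u(x)=\min\{n\colon x\in D_n\}$ is locally bounded. Let $s\ge u$ be given by Proposition~\ref{domination}. Then $U_n\subset D_1\cup\dots\cup D_n$ and $\|s\|_{0,U_n}\le n$. These are the only properties of $s$ used in that proof to verify the hypotheses of Proposition~\ref{patching}, which now yields an entire mapping.
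\end{proof}

\section{Separating polynomials and nonseparable spaces}

Without separability the balls of a cover cannot be enumerated. We distribute them into countably many families, and we attach to each ball a product of coordinates which makes its family summable. Indexing by finite sets of coordinates follows Toru\'nczyk \cite{To}. The coordinates come from the known injection of a superreflexive space into some $\ell_p(\Gamma)$ (see \cite{FGHZ}). We need one more property of this injection, so we give the argument.

\begin{lemma}\label{coordinates}
Let $E$ be superreflexive. There are an even integer $p$, a constant $C$, functionals $(x'_\gamma)_{\gamma\in\Gamma}$ in $E'$ and separable subspaces $(E_\gamma)_{\gamma\in\Gamma}$ of $E$ such that, for all $x\in E$,
$$
\sum_\gamma x'_\gamma(x)^p\le C\|x\|^p\qquad\text{and}\qquad x\in\overline{\operatorname{span}}\bigcup\{E_\gamma\colon x'_\gamma(x)\ne0\}.
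$$
\end{lemma}

\begin{proof}
By Pisier's theorem \cite{Pi}, we may renorm $E$ so that its modulus of convexity is at least $ct^p$, for some $c>0$ and some even $p$. Let $\Pi$ be a contractive projection on a subspace of $E$, and let $x$ be a unit vector of that subspace. Then
$$
\|\Pi x\|^p\le\|\Pi x\|\le\Big\|\frac{x+\Pi x}2\Big\|\le1-c\|x-\Pi x\|^p.
$$
By homogeneity, for every $x$ in the subspace,
\begin{equation}\label{projection}
c\|x-\Pi x\|^p\le\|x\|^p-\|\Pi x\|^p .
\end{equation}

We prove the assertion, with $C=1$, for all closed subspaces $X$ of $E$, by induction on the density. If $X$ is separable, take a sequence $(x'_n)_n$ which separates its points, with $\|x'_n\|\le2^{-n}$, and put $E_n=X$.

If $X$ is nonseparable then, being reflexive, it has a projectional resolution of the identity \cite{Li}, \cite[Chapter VI]{DGZ}. This is a transfinite sequence of contractive projections $P_\alpha$, running from $0$ to the identity, such that $P_\alpha P_{\alpha'}=P_{\min\{\alpha,\alpha'\}}$, each orbit $\alpha\mapsto P_\alpha x$ is continuous, and the range of each $Q_\alpha=P_{\alpha+1}-P_\alpha$ has smaller density than $X$. Continuity of the orbits gives $x\in\overline{\operatorname{span}}\{Q_\alpha x\}_\alpha$. By \eqref{projection},
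$$
c\|Q_\alpha x\|^p\le\|P_{\alpha+1}x\|^p-\|P_\alpha x\|^p .
$$
Since $\|P_\alpha x\|$ is nondecreasing in $\alpha$, we get $c\sum_\alpha\|Q_\alpha x\|^p\le\|x\|^p$. Apply the inductive hypothesis to each $Q_\alpha X$. The functionals $c^{1/p}x'_\gamma\circ Q_\alpha$ so obtained, together with their subspaces, have the required properties.
\end{proof}

\begin{theorem}\label{nonsep}
Let $E$ be a Banach space, of any density, with a separating polynomial. Then every continuous mapping $f\colon U\to F$ is $C^0$-finely approximable by analytic mappings.
\end{theorem}

\begin{proof}
Take $k=0$ and $q=P$, a $d$-homogeneous polynomial with $P(x)\ge\|x\|^d$. Then $\cR(E;F)$ is the space of continuous polynomials. Let $\mathcal W(E;F)$ be the space of mappings which are uniform limits of polynomials on each bounded set. Its members are bounded and uniformly continuous on bounded sets. The bump $\beta\circ P$ has a Lipschitz derivative, and a space with such a bump is superreflexive \cite[Section V.3]{DGZ}. So Lemma~\ref{coordinates} applies. Fix a continuous $\ep\colon U\to(0,\infty)$.

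We first approximate $f$ by a quotient of members of $\mathcal W$. For each finite set $A\subset\Gamma$, possibly empty, let $(v_{A,i})_i$ be a dense sequence in the span of $\bigcup_{\gamma\in A}E_\gamma$. Consider a triple $\tau=(n,i,m)$ of integers, with $n\ge0$ and $i,m\ge1$. Let $\mathcal F_\tau$ be the family of sets $A$ with $n$ elements for which $v=v_{A,i}$ satisfies
\begin{equation}\label{good}
\begin{gathered}
B(v,1/m)\subset U,\qquad\|v\|\le m,\qquad\|f(v)\|\le m,\\
\ep(y)\ge1/m\quad\text{and}\quad\|f(y)-f(v)\|\le\ep(y)\quad\text{for }y\in B(v,1/m).
\end{gathered}
\end{equation}
Define
$$
w_{\tau,A}(x)=\beta\big(P(m(x-v_{A,i}))\big)\prod_{\gamma\in A}x'_\gamma(x)^p,\qquad
W_\tau=\sum_{A\in\mathcal F_\tau}w_{\tau,A},\qquad
H_\tau=\sum_{A\in\mathcal F_\tau}w_{\tau,A}\,f(v_{A,i}).
$$
The sums converge absolutely, because
\begin{equation}\label{summable}
\sum_{|A|=n}\ \prod_{\gamma\in A}x'_\gamma(x)^p\le(C\|x\|^p)^n .
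\end{equation}

When $x$ runs over a bounded set, the arguments of $\beta$ stay in a compact interval independent of $A$. Replace $\beta$ by a polynomial which is uniformly close to it on this interval. By \eqref{summable}, the resulting changes in $W_\tau$ and $H_\tau$ are uniformly small on the bounded set. The new sums converge at every point of $E$ and their terms have bounded degree, so they are polynomials. They are continuous, since they are bounded on bounded sets. Thus $W_\tau$ and $H_\tau$ belong to $\mathcal W$. Both vanish off $U\cap B(0,m+1)$, so they are bounded. By \eqref{good}, $\|H_\tau-W_\tau f\|\le W_\tau\ep$ on $U$, and $\ep\ge1/m$ wherever $W_\tau>0$.

Let $x\in U$. For large $m$, every $v\in B(x,1/m)$ satisfies \eqref{good}. By Lemma~\ref{coordinates}, there are a finite set $A\subset\{\gamma\colon x'_\gamma(x)\ne0\}$ and an index $i$ with $P(m(x-v_{A,i}))\le\frac12$. Then $W_\tau(x)>0$ for $\tau=(|A|,i,m)$.

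Enumerate the triples as $\tau_l=(n_l,i_l,m_l)$, $l\ge1$. Choose $c_l>0$ with $c_lW_{\tau_l}\le2^{-l}/m_l$ and $c_l\|H_{\tau_l}\|\le2^{-l}$ on $E$. The mappings $W=\sum_lc_lW_{\tau_l}$ and $H=\sum_lc_lH_{\tau_l}$ belong to $\mathcal W$. Moreover, $U=\{W>0\}$ and $W\le\ep$ on $U$. The quotient $f_0=H/W$ satisfies $\|f-f_0\|\le\ep$ on $U$.

It remains to approximate $f_0$. Put
$$
C_n=\{x\colon W(x)\ge2/n,\ P(x/n)\le\tfrac18\},\qquad D_n=\{x\colon W(x)>1/n,\ \|x\|<n\}.
$$
Let $Q_n$ be a polynomial within $\frac14$ of $2\beta(nW/2)$ on $B(0,n)$, and let $a_n(x)=Q_n(x)^2+P(x/n)$. Then $0\le a_n\le\frac14$ on $C_n$, and $a_n\ge1$ off $D_n$. Hence Lemma~\ref{exhaustion} applies with $\Phi_n(\lambda,x)=\lambda a_n(x)$. Since the sets $D_n$ increase, it gives a function $s$ with $U_n\subset D_n$.

On $U_n$ we have $\ep\ge W>1/n$. As $W$ is uniformly continuous on bounded sets, $O_n=D_{n+1}$ contains $U_n+B(0,\eta)$ for some $\eta>0$. On $O_n$ we have $f_0=(G\circ W)H$, where $G\in C^\infty(\R)$ equals $1/t$ for $t\ge1/(n+1)$. So $f_0\in\cRb_0(O_n;F)$, and $f_0$ is uniformly continuous on $O_n$. Proposition~\ref{patching} gives an analytic mapping $g$ with $\|f_0-g\|\le\ep$. Therefore $\|f-g\|\le2\ep$ on $U$.
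\end{proof}

Theorem~\ref{nonsep} applies to every real Hilbert space, and to $L_p(\mu)$ for every even $p$ and every measure $\mu$. In the absence of $c_0$ its hypothesis is also necessary.

\begin{corollary}
Let $E$ be a Banach space which does not contain $c_0$. Then every continuous function on $E$ is a uniform limit of analytic functions if and only if $E$ has a separating polynomial.
\end{corollary}

\begin{proof}
One implication is Theorem~\ref{nonsep}. For the other, approximating the norm gives a separating function $q$, as in Theorem~\ref{main}. Then $\beta\circ q$ is a $C^\infty$ bump. By Deville's theorem \cite{De1,De2}, a space which has a $C^\infty$ bump and does not contain $c_0$ has a separating polynomial.
\end{proof}

\end{document}
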